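\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,stmaryrd,mathtools,hyperref}
\usepackage[margin=2cm]{geometry}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}[defi]{Remark}
\theoremstyle{plain}
\newtheorem{teo}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{pro}[defi]{Proposition}
\newtheorem{cor}[defi]{Corollary}
\newcommand{\he}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\W}{\mathbb W}
\newcommand{\T}{\mathsf T}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\pp}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\curr}[1]{\llbracket #1\rrbracket}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
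\DeclareMathOperator*{\esup}{ess\,sup}
\DeclareMathOperator*{\einf}{ess\,inf}

\begin{document}
\title[Boundary regularity in Heisenberg groups]{Boundary regularity for area-minimizing hypersurfaces in Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue of the Hardt--Simon boundary regularity theorem in the sub-Riemannian Heisenberg groups $\he^n$, $n\ge2$: an area-minimizing Rumin current of codimension one, bounded by a $C^{1,\alpha}_\he$-regular submanifold, is regular at every boundary point. In particular, every solution of Plateau's problem for a compact connected contour is, near the contour, a $C^{1,\alpha}_\he$-regular hypersurface with boundary, and it is smooth up to the boundary if the contour is smooth.
\end{abstract}
\maketitle

\section{Introduction}
A theorem of R.~Hardt and L.~Simon \cite{HS} says that area-minimizing hypersurfaces of Euclidean space have no singularities on their boundary. More precisely, if a minimizing integral current of codimension one is bounded by an oriented $C^{1,\alpha}$ submanifold, then near that submanifold its support is a $C^1$ hypersurface, with or without boundary. Our goal is to prove the corresponding theorem in Heisenberg groups.

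The Heisenberg group $\he^n$ is $\R^{2n+1}$ with a nilpotent group law, a left-invariant horizontal distribution of rank $2n$, and a homogeneous distance of Hausdorff dimension $Q=2n+2$. To pose Plateau's problem in it one needs {\em currents} and {\em contours}. Franchi, Serapioni and Serra Cassano \cite{FSSC07} introduced $C^1_\he$-regular submanifolds, and defined currents and their boundary $\pp_c$ by duality with Rumin's complex \cite{Ru}; see also \cite{FP}. Di Marco, Julia, Nicolussi Golo and Vittone \cite{DJNV} defined $C^1_\he$-regular submanifolds with boundary and proved Stokes' Theorem $\pp_c\curr S=\curr{\pp S}$ for them. Such submanifolds are therefore competitors in Plateau's problem. We show that, near the contour, the solutions belong to the same class.

We write $C^{1,\alpha}_\he$ for the functions whose horizontal gradient is locally $\alpha$-H\"older continuous for the Heisenberg distance.

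\begin{defi}
A {\em $C^{1,\alpha}_\he$ contour} in an open set $O\subset\he^n$ is a non-empty, relatively closed, oriented submanifold $\Gamma\subset O$ which is locally of the form $\{f_1=f_2=0\}$, where $f_1,f_2\in C^{1,\alpha}_\he$ have linearly independent horizontal gradients. A {\em $C^{1,\alpha}_\he$ hypersurface with boundary $\Gamma$} is a $C^{1,\alpha}_\he$-regular hypersurface which, near each point of $\Gamma$, equals $\{f_2=0,\ f_1>0\}$ for some such pair.
\end{defi}

By \cite[Theorem 3.2]{DJNV}, these hypersurfaces are $C^1_\he$-regular submanifolds with boundary. Area-minimizing currents are defined in Section~\ref{sub:currents}; they are integer rectifiable by definition. Here is our main result.

\begin{teo}\label{main}
Let $n\ge2$ and $0<\alpha<1$. Let $\Gamma$ be a $C^{1,\alpha}_\he$ contour in an open set $O\subset\he^n$, and let $\T$ be an area-minimizing $2n$-current in $O$ with $\pp_c\T=\curr\Gamma$. Then every point of $\Gamma$ has a neighbourhood in which one of the following holds:
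\begin{enumerate}[label=(\roman*)]
\item $\T=\curr S$, where $S$ is a $C^{1,\alpha}_\he$ hypersurface with boundary $\Gamma$. Moreover $S$ is $C^\infty$ away from $\Gamma$, and $C^\infty$ up to $\Gamma$ if $\Gamma$ is a $C^\infty$ submanifold;
\item $\T=\mu\curr S+(\mu-1)\curr{S'}$, where $\mu\ge2$ is an integer and $S,S'$ are the two parts into which $\Gamma$ divides an oriented $C^\infty$ minimal hypersurface without characteristic points.
\end{enumerate}
\end{teo}

No convexity, flatness, density bound or graph structure is assumed. The second alternative occurs already for currents contained in a vertical hyperplane. It disappears in the global problem for a connected contour.

\begin{cor}\label{plateau}
Let $\Gamma\subset\he^n$, $n\ge2$, be a compact connected $C^{1,\alpha}_\he$ contour. Among the integer rectifiable $2n$-currents with boundary $\curr\Gamma$ there is one of least, finite mass. Every such current has compact support and satisfies alternative (i) at every point of $\Gamma$.
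\end{cor}

Theorem~\ref{main} applies to any smooth oriented submanifold of codimension two outside its characteristic set, which is closed and negligible \cite{Ma}. We say nothing about characteristic boundary points. The theorem is false for $n=1$, which for hypersurfaces is the critical case of \cite{DJNV}. Indeed, the plane $\{t=0\}\subset\he^1$ is area-minimizing \cite{CHY}, hence so is its half $\{t=0,\ y>0\}$. This half-plane is bounded by a horizontal line, but it is its own blow-up at the origin and it is not vertical.

Earlier work on Plateau's problem for hypersurfaces of $\he^n$ concerns graphs. Existence, uniqueness and Lipschitz regularity results for graphs in the $t$ direction are in \cite{Pa,CHY,PSTV}, and Monti and Vianello \cite{MVi} treat intrinsic graphs in $\he^1$. Two tools of the Euclidean theory \cite{Al,HS} are missing here. The first is the monotonicity formula. The same obstacle arises for anisotropic integrands in Euclidean space, where Novack and Resende \cite{NR} recently used mean convex barriers to find flat blow-ups at boundary points, leaving full boundary regularity open. The second is an interior $\ve$-regularity theorem. Lipschitz approximation, a height estimate and a partial harmonic approximation are due to Monti and to Monti and Vittone \cite{Mo1,MV,Mo2}, and Capogna, Citti and Manfredini \cite{CCM} proved smoothness for Euclidean Lipschitz vanishing viscosity solutions. Having no reference for the interior statement that we need, we prove it in Section~\ref{sec:flat} as an auxiliary step.

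The boundary argument goes as follows. We write $\Gamma=\{f=0\}$ with $f$ complex valued, and we encode $\T$ by a determination $\Theta$ of the argument of $f$ which jumps along $\T$. This device is familiar from the theory of circle-valued maps \cite{BM}, and the angle around the boundary is also central in \cite{HS}. A maximum principle on the cyclic cover of the complement of $\Gamma$ (Lemma~\ref{barrier}) replaces monotonicity. It shows that $\Theta$ is bounded, and leads to the fact that the oscillation of $\Theta$ tends to an integer multiple $2\pi\mu$ of $2\pi$, at a H\"older rate. There are then $\mu$ sheets tangent to one half-hyperplane. As in \cite{HS}, a Hopf lemma forces them to coincide, and in Section~\ref{sec:sheet} we show that they form a hypersurface with boundary. In Section~\ref{sec:proof} we remove this hypersurface from $\T$ and identify what remains.

\section{Notation and preliminary results}
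We fix $n\ge2$ and $\alpha\in(0,1)$. Constants $c,C>0$ depend on $n$, on $\alpha$, and on the order of differentiation under consideration. From Section~\ref{sec:angle} on, except in Lemma~\ref{barrier}, they may also depend on the given contour and current.

\subsection{Heisenberg groups and intrinsic graphs}
Points of $\he^n$ are $p=(z,t)$ with $z=(x,y)\in\R^{2n}$. The group law and the dilations $\delta_r$ are those of \cite{DJNV}. The horizontal frame $W_1,\dots,W_{2n}$ consists of $X_j=\pp_{x_j}-\frac{y_j}2\pp_t$ and $Y_j=\pp_{y_j}+\frac{x_j}2\pp_t$. We put $\nabla F=(W_iF)_i$ and $\nabla^2F=(W_iW_jF)_{ij}$. We use the norm $\|p\|=(|z|^4+16t^2)^{1/4}$, its distance $d$, and its open balls $B(p,r)$ and $B_r=B(0,r)$, which are convex. We identify $v\in\R^{2n}$ with $(v,0)$. Unitary maps of $z$ are isometric automorphisms and act transitively on unit vectors. The norms $C^l$ are Euclidean.

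The subgroup $\W=\{x_1=0\}$ is the direct product $\R\times\he^{n-1}$, with points $w=(y_1,w')$. Its horizontal frame $Z_1,\dots,Z_{2n-1}$ consists of $Z_1=\pp_{y_1}$ and of $X_j,Y_j$ with $j\ge2$. It is bracket generating because $n\ge2$. We call $h$ {\em harmonic} if $Lh=0$, where $L=\sum Z_i^2$. Harmonic functions satisfy Harnack's inequality and the estimates $|Z^Ih(w)|\le Cr^{-|I|}\sup_{\W\cap B(w,r)}|h|$; see \cite{BLU}. Thus an entire harmonic function which is non-negative, or has sublinear growth, is constant. Continuous viscosity solutions of $Lh=0$ are harmonic: compare with $h_0\pm\eta y_1^2$, where $h_0$ solves the Dirichlet problem on a regular domain.

Every point is uniquely written as $p=w\cdot se_1$, with $w\in\W$ and $s=x_1(p)$. In these coordinates the horizontal frame consists of $X_1=\pp_s$, $Z_1^s=Z_1+s\pp_t$, and $Z_i^s=Z_i$ for $i\ge2$. The {\em graph} of a function $\psi$ on $\W$ is the zero set of $F_\psi(p)=s-\psi(w)$.

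For $F\in C^2$ with $\nabla F\ne0$ we put $\nu=\nabla F/|\nabla F|$ and
\[
\A F=\sum_{i,j}(\delta_{ij}-\nu_i\nu_j)W_iW_jF=|\nabla F|\operatorname{div}\nu .
\]
A computation gives $-\A F_\psi(w\cdot se_1)=\M_s\psi(w)$, where
\[
\M_s\psi=\sum_{i,j}\Big(\delta_{ij}-\frac{\psi_i\psi_j}J\Big)Z^s_iZ^s_j\psi+\frac{\psi_1\,\pp_t\psi}J,
\qquad\psi_i=Z_i^s\psi,\quad J=1+\sum_i\psi_i^2 .
\]
The minimal surface operator is $\M\psi(w)=\M_{\psi(w)}\psi(w)$. It is a smooth, degenerate elliptic function of the $2$-jet of $\psi$, and its linearization at $0$ is $L$. If $\psi_r=r^{-1}\psi\circ\delta_r$, then $\M\psi_r=r(\M\psi)\circ\delta_r$. Since $\pp_t=[X_2,Y_2]$, we also have
\begin{equation}\label{error}
|\M_s(\ve\psi)-\ve L\psi|\le C(K)\,\ve^2r^{-3}
\end{equation}
at any point where $|s|\le K\ve$, $\ve\le r$, and $|Z^I\psi|\le Kr^{-|I|}$ for $1\le|I|\le4$.

\subsection{Submanifolds and currents}\label{sub:currents}
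We use two standard theorems in the following form.
\begin{enumerate}[leftmargin=3em]
\item[(IF)] If $g\in C^1_\he$ is $\R^2$-valued, $g(p)=0$ and $\nabla g(p)$ is onto, then $p$ has arbitrarily small neighbourhoods homeomorphic to a product $D\times(-a,a)^2$, with $D$ connected, on which $g$ is the second projection; see \cite{FSSC07} and \cite[Lemma 2.10]{JNV}. Moreover, $|g|$ is comparable near $p$ to the distance from $\{g=0\}$.
\item[(W)] Let $K$ be compact, let $0<\beta<1$, and let $\nu:K\to\R^{2n}$ satisfy
\begin{equation}\label{whitney}
|\nu(p)-\nu(q)|\le Cd(p,q)^\beta,\qquad|\langle\nu(p),z(q)-z(p)\rangle|\le Cd(p,q)^{1+\beta}.
\end{equation}
Then there is $F\in C^{1,\beta}_\he$ with $F=0$ and $\nabla F=\nu$ on $K$; see \cite{FSSC01,VP}. Off $K$ it is given by $\sum\zeta_i\langle\nu(p_i),z-z(p_i)\rangle$ for a Whitney partition of unity. Hence it is smooth there, and $|\nabla^2F|\le C'\dist(\cdot,K)^{\beta-1}$ near $K$.
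\end{enumerate}

Let $\sigma$ be the spherical measure of dimension $Q-1$, normalized to agree with the horizontal perimeter on $C^1_\he$ hypersurfaces. Rumin $2n$-forms are the contractions of the volume form with horizontal vector fields. We therefore identify a $2n$-current $\T$ of locally finite mass with an $\R^{2n}$-valued Radon measure, whose total variation $|\T|$ is the mass. An oriented $C^1_\he$ hypersurface with horizontal unit normal $\nu_S$ gives $\curr S=\nu_S\,\sigma\res S$.

\begin{defi}
A $2n$-current in $O$ is {\em integer rectifiable} if it is a countable sum $\sum\curr{S_i}\res A_i$, with $S_i$ oriented $C^1_\he$ hypersurfaces, $A_i\subset S_i$ Borel sets, and $\sum\sigma\res A_i$ locally finite. Such a current $\T$ is {\em area-minimizing} if $|\T|(K)\le|\T+\mathsf R|(K)$ for every compact $K\subset O$ and every integer rectifiable $\mathsf R$ with $\pp_c\mathsf R=0$ and $\spt\mathsf R\subset K$. For integer rectifiable currents we write $\T'\preceq\T$ if $|\T|=|\T'|+|\T-\T'|$.
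\end{defi}

If $\T'\preceq\T$ and $\T$ is area-minimizing, then so is $\T'$, by the triangle inequality. Contours are $\sigma$-null, so they carry no mass. We write $Du$ for the distributional horizontal gradient, and $BV$ for the corresponding space.

\begin{lem}\label{cycles}
If $u\in BV_{\rm loc}(O;\Z)$, then $Du$ is an integer rectifiable cycle and $|Du|=\sum_k|D\chi_{\{u\ge k\}}|$. If $O$ is convex, every integer rectifiable cycle in $O$ has this form.
\end{lem}
\begin{proof}
The first statement follows from the coarea formula and the structure theorem of \cite{FSSC01}. Conversely, Rumin's complex computes cohomology with compact supports, so a cycle in a convex set annihilates all compactly supported divergence-free horizontal fields. It is therefore equal to $Du$ for some $u\in BV_{\rm loc}(O)$. Each $\curr{S_i}$ is locally the gradient of a characteristic function. Hence, on almost every integral line of each $W_j$, the derivative of $u$ is a sum of Dirac masses with integer weights. It follows that $D(e^{2\pi iu})=0$, so $u$ is integer valued up to a constant.
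\end{proof}

\begin{lem}\label{cutoff}
Let $\T$ be an area-minimizing cycle in $O$. If $v\in BV_{\rm loc}(O)$ and $\zeta\in C_c^\infty(O;[0,1])$, then
\[
\int\zeta\,d|\T|\le\int\zeta\,d|\T+Dv|+\int|v||\nabla\zeta| .
\]
\end{lem}
\begin{proof}
Locally $\T=Du$ with $u$ integer valued, so the coarea formula gives
\[
|\T+D(\zeta v)|=\int_0^1|\T+D\lfloor\zeta v+\theta\rfloor|\,d\theta .
\]
Thus on $\spt\zeta$ the mass of $\T$ is at most that of $\T+D(\zeta v)=(1-\zeta)\T+\zeta(\T+Dv)+v\nabla\zeta$.
\end{proof}

\subsection{Perimeter minimizers}
A set $E$ is a {\em minimizer} in $O$ if $D\chi_E$ is area-minimizing in $O$. By the coarea formula, this is the usual notion of perimeter minimizer. Inclusions involving $E$ are understood up to null sets, while $\overline E$ and $\pp E$ refer to the representative with $\pp E=\spt D\chi_E$. The following facts are standard; see \cite{MV,FSSC01}.
\begin{enumerate}[label=(P\arabic*),leftmargin=3em]
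\item If $p\in\pp E$ and $B(p,2r)\subset O$, then $E$ and its complement have volume at least $cr^Q$ in $B(p,r)$, and $cr^{Q-1}\le|D\chi_E|(B(p,r))\le Cr^{Q-1}$.
\item A sequence of minimizers has a subsequence converging in $L^1_{\rm loc}$ to a minimizer. Closures and boundaries converge in the sense of Kuratowski.
\item $-D\chi_E=\nu_E\,\sigma\res\pp E$, and at $\sigma$-a.e.\ point of $\pp E$ the blow-up of $E$ is the half-space $\{\langle\nu_E,z\rangle<0\}$.
\end{enumerate}
If $u$ is integer valued and $Du$ is area-minimizing, then the sets $\{u\ge k\}$ are minimizers. By (P1) only finitely many of their boundaries meet a given compact set, so $u$ is locally bounded.

\begin{lem}\label{touch}
Let $E$ be a minimizer and let $F\in C^2$. If $F|_{\pp E}$ has a local maximum at $p$ and $\nabla F(p)\ne0$, then $\A F(p)\le0$.
\end{lem}
\begin{proof}
Passing to the complement if necessary, we have $E\subset\{F\le F(p)\}$ near $p$. Subtract from $F$ the fourth power of the Euclidean distance from $p$. For $a$ slightly smaller than $F(p)$, the set $E_a=E\cap\{F>a\}$, taken in a small neighbourhood of $p$, is then relatively compact there and has positive volume. If $\A F(p)>0$, the divergence theorem gives, for almost every such $a$,
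\[
0<\int_{E_a}\operatorname{div}\frac{\nabla F}{|\nabla F|}\le|D\chi_E|(\{F>a\})-\sigma(E\cap\{F=a\}).
\]
So removing $E_a$ lowers the perimeter, a contradiction.
\end{proof}

We say that functions $g_j$ on $\pp E_j$ {\em converge} to a function $h$ on a subset of $\W$ if $g_j(p_j)\to h(w)$ whenever $p_j\in\pp E_j$ and $p_j\to w$, along any subsequence.

\begin{lem}\label{linear}
Let $E_j$ be minimizers, let $\lambda_j\to0^+$, and let $P_j\to0$ in $C^2$, with $\M P_j=o(\lambda_j)$ uniformly. Put $g_j=\lambda_j^{-1}F_{P_j}|_{\pp E_j}$. If $\psi$ is smooth and $g_j-\psi(w)$ has local maxima of bounded value at points $p_j\to w_0\in\W$, then $L\psi(w_0)\ge0$. The opposite inequality holds for minima. Hence, if $\pp E_j\to\W$ in an open set and $g_j$ converges there to a continuous function $h$, then $h$ is harmonic.
\end{lem}
\begin{proof}
Let $a_j$ be the maximum value. By Lemma~\ref{touch}, at the projection of $p_j$ to $\W$ we have
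$0\le\M(P_j+\lambda_j(\psi+a_j))=\M P_j+\lambda_jL\psi+o(\lambda_j)$.
\end{proof}

\begin{lem}\label{halfspace}
Let $E$ be a minimizer in $O$ contained in $H=\{x_1\le0\}$. Then $E=H$ near every point of $\pp E\cap\W$.
\end{lem}
\begin{proof}
We first show that $K=\pp E\cap\W$ is open in $\W$. If not, by Bony's propagation theorem \cite{Bo} there is a closed Euclidean ball $D\subset\W$, of centre $a$ and radius $R$, which meets $K$ only at one point $w_0\in\pp D$, where some $Z_i$ is transversal to $\pp D$. For large $\Lambda$ the function $\psi=e^{-\Lambda R^2}-e^{-\Lambda|w-a|^2}$ satisfies $L\psi<0$ near $w_0$. Let $N\subset\he^n$ be a small compact neighbourhood of $w_0$. On $\pp E\cap\pp N$, either $\psi>0$, or $w\in D$ and then $s$ is below a negative constant. So $F_{\lambda\psi}<0$ there for small $\lambda>0$, while $F_{\lambda\psi}(w_0)=0$. The maximum of $F_{\lambda\psi}$ on $\pp E\cap N$ is thus attained inside $N$, at a point where $\lambda\psi\le s\le0$. There $\M_s(\lambda\psi)=\lambda L\psi+O(\lambda^2)<0$, contradicting Lemma~\ref{touch}.

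By (P3), near a point $w\in K$ we now have $D\chi_E\res\W=D\chi_H$. Thus $E'=H\setminus E$ satisfies $-D\chi_{E'}\preceq D\chi_E$ and $|D\chi_{E'}|(\W)=0$ there. The first part of the proof and (P3), applied to the minimizer $E'$, give $w\notin\pp E'$. Since $w\in\overline{\{x_1>0\}}$, the set $E'$ is empty near $w$.
\end{proof}

A {\em wedge} is a region bounded by two distinct vertical half-hyperplanes with a common edge. By Lemma~\ref{halfspace}, applied to the wedge or to its complement, a minimizing wedge is a half-space.

\section{Flat perimeter minimizers}\label{sec:flat}
We say that $E$ is {\em $\ve$-flat in $B(p,r)$ in the direction $\nu$} if, in this ball,
\[
\{\langle\nu,z-z(p)\rangle<-\ve r\}\subset E\subset\{\langle\nu,z-z(p)\rangle\le\ve r\}.
\]
If no direction is named, it is $e_1$. In this section we prove that flat minimizers are smooth and satisfy a Harnack inequality.

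\subsection{Improvement of flatness}
The scheme is Savin's \cite{Sa}. In place of the Alexandrov--Bakelman--Pucci estimate, which is unavailable here, we use barriers built from Poisson integrals.

\begin{pro}\label{harmonic}
Let $E_j$ be minimizers in $O$ with $\{x_1<-\ve_j\}\subset E_j\subset\{x_1\le\ve_j\}$ in $O$, where $\ve_j\to0^+$. Then a subsequence of $\ve_j^{-1}x_1|_{\pp E_j}$ converges to a harmonic function on $\W\cap O$.
\end{pro}
\begin{proof}
Along a subsequence, the sets $\{(w,s/\ve_j):w\cdot se_1\in\pp E_j\}$ have a Kuratowski limit in $(\W\cap O)\times[-1,1]$. Its fibres are non-empty. Let $h^+(w)$ and $h^-(w)$ be the maximum and minimum of the fibre over $w$. If $h^+=h^-$, this function is continuous, and it is harmonic by Lemma~\ref{linear}. After a translation and a dilation, it suffices to prove $h^+(0)=h^-(0)$ when $O\supset B_6$.

\emph{Step 1: the height hardly oscillates at scale $\ve_j$.}
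Consider the non-negative measures $m_j=|D\chi_{E_j}|+X_1\chi_{E_j}$. Lemma~\ref{cutoff} with $v=\chi_{\{x_1<0\}}-\chi_{E_j}$, and an integration by parts, give $m_j(B_5)\le C\ve_j$.

Fix $K\ge1$. For $w\in\W\cap B_4$, let $g_j^+(w)$ and $g_j^-(w)$ be the maximum and minimum of $x_1/\ve_j$ on $\pp E_j\cap\overline B(w,K\ve_j)$. For each $a>0$ there are $K',a'>0$ such that, for large $j$,
\[
g_j^+(w)-g_j^-(w)\ge a\quad\Longrightarrow\quad m_j(B(w,K'\ve_j))\ge a'\ve_j^{Q-1}.
\]
Otherwise we could rescale by $\ve_j$ and use (P2) to get an entire minimizer $E$ with $|D\chi_E|=-X_1\chi_E$, such that $x_1$ is not constant on $\pp E$. But then $\chi_E$ is annihilated by $Y_1$ and by $X_i,Y_i$ for $i\ge2$, hence by $\pp_t$. It is therefore a monotone function of $x_1$, a contradiction.

By Fubini's theorem, the set $\{g_j^+-g_j^-\ge a\}$ has measure $O(m_j(B_5))$. Hence
\begin{equation}\label{L1}
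g_j^+-g_j^-\to0\quad\text{in }L^1(\W\cap B_4).
\end{equation}

\emph{Step 2: Poisson integrals.}
Let $\mathsf P_y$, $y>0$, be the Poisson kernel of the sub-Laplacian of $\he^{n-1}$, obtained from the heat kernel by subordination. Then $\mathsf P_y=y^{-2n}\mathsf P_1\circ\delta_{1/y}$, where $\mathsf P_1$ is bounded, non-negative and has integral one. For bounded $g$, the function $g*\mathsf P_y(w')$ is harmonic in $(y,w')$.

Fix $\eta\in(0,1)$ and put $k=\Lambda/\eta$, where $\Lambda=\Lambda(n)\ge1$ is chosen below. Take $K>k+1$ so large that $\mathsf P_1$ has mass at most $\eta/2$ outside the ball of radius $(K-k-1)/k$. By \eqref{L1} there are $b\in(0,\eta)$ and a subsequence along which $g_j^+-g_j^-\to0$ in $L^1(\{y_1=-b,\ \|w'\|<2\})$. Put $y=y_1+b$. Let $u_j^\pm$ be the Poisson integrals of $g_j^\pm(-b,\cdot)\chi_{\{\|w'\|<2\}}$. They are harmonic on $\{y>0\}$, and
\begin{equation}\label{poisson}
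|u_j^\pm|\le1,\qquad|Z^Iu_j^\pm|\le Cy^{-|I|},\qquad(u_j^+-u_j^-)(0)\to0 .
\end{equation}
Suppose that $w\cdot se_1\in\pp E_j$, $y(w)=k\ve_j$ and $\|w'\|\le1$. Then $g_j^+(-b,\cdot)\ge s/\ve_j$ within distance $(K-k-1)\ve_j$ of $w'$. By the choice of $K$,
\begin{equation}\label{face}
s/\ve_j\le u_j^+(w)+\eta .
\end{equation}

\emph{Step 3: comparison.}
Let $D_j=\{k\ve_j\le y\le1,\ \|w'\|\le1\}$ and $v=2\|w'\|^4+Ay(2-y)$, where $A=A(n)\ge2$ is such that $Lv\le0$ on $D_j$. Define
\[
\psi_j=u_j^++v+2\eta-\Lambda\ve_j/y .
\]
On $D_j$ we have $\Lambda\ve_j/y\le\eta$. So $|Z^I\psi_j|\le Cy^{-|I|}$ for $1\le|I|\le4$, with $C$ independent of $\Lambda$. By \eqref{error}, if $|s|\le\ve_j$ and $\Lambda$ is large, then
\[
\M_s(\ve_j\psi_j)\le(C-2\Lambda)\ve_j^2y^{-3}<0 .
\]
By Lemma~\ref{touch}, the restriction of $s-\ve_j\psi_j$ to $\pp E_j$ has no local maximum over the interior of $D_j$. It is non-positive over $\pp D_j$: use \eqref{face} where $y=k\ve_j$, and $v\ge2$ on the rest. Therefore $s/\ve_j\le u_j^++v+2\eta$ on $\pp E_j$ over $D_j$. Symmetrically, $s/\ve_j\ge u_j^--v-2\eta$. By \eqref{poisson},
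\[
h^+(0)-h^-(0)\le2v(0)+4\eta\le(4A+4)\eta ,
\]
and $\eta$ is arbitrary.
\end{proof}

\begin{lem}\label{c1a}
Let $E$ be a minimizer in $B_4$ which is $\ve$-flat there, with $\ve$ small enough. For every $p\in\pp E\cap B_2$ there is a unit vector $\nu(p)$ such that $E$ is $C\ve r^\alpha$-flat in $B(p,r)$ in the direction $\nu(p)$, for all $r\le1$. Moreover, on $\pp E\cap B_2$,
\[
|\nu(p)-e_1|\le C\ve,\qquad|\nu(p)-\nu(q)|\le C\ve\,d(p,q)^\alpha,\qquad|x_1(p)-x_1(q)|\le C\ve\,d(p,q).
\]
\end{lem}
\begin{proof}
A harmonic function on $\W\cap B_1$ with $|h|\le1$ and $h(0)=0$ satisfies $|h(w)-\langle a,z\rangle|\le C\|w\|^2$ for some $a\perp e_1$ with $|a|\le C$. Fix $\theta\in(0,\frac12)$ with $2C\theta\le\theta^\alpha$. Arguing by contradiction with Proposition~\ref{harmonic}, we obtain the following for small $\ve$. If $0\in\pp E$ and $E$ is $\ve$-flat in $B_1$, then it is $\theta^\alpha\ve$-flat in $B_\theta$, in a direction within $C\ve$ of $e_1$. Iterating at $p$, we obtain directions which converge geometrically to $\nu(p)$. The H\"older estimate follows by comparing the flatness in $B(q,r)$ with that in $B(p,2r)$, where $r=d(p,q)$. The last estimate follows from the flatness and the first estimate.
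\end{proof}

\subsection{Smoothness}
We combine Simon's scaling argument \cite{Si} with approximation by polynomials, in the manner of Campanato \cite{Cam} and Caffarelli \cite{Caf}.

\begin{lem}\label{holder}
Let $E$ be a minimizer in $B_4$ which is $\ve$-flat there, and let $\|P\|_{C^2(\W\cap B_2)}\le\ve$. If $\ve$ is small enough, then the $\frac12$-H\"older seminorm of $F_P$ on $\pp E\cap B_{1/2}$ is at most $CN$, where
\[
N=\sup_{\pp E\cap B_1}|F_P|+\sup_{\W\cap B_2}|\M P| .
\]
\end{lem}
\begin{proof}
For distinct $p,q\in\pp E\cap B_1$ put
\[
r=d(p,q),\qquad\varrho=1-\max\{\|p\|,\|q\|\},\qquad a=|F_P(p)-F_P(q)| .
\]
The supremum $A$ of $a(\varrho/r)^{1/2}$ is finite, since $F_P$ is Lipschitz. We claim that $A\le CN$.

If not, there is a sequence with $\ve_j\to0$ and $A_j/N_j\to\infty$. Choose $p_j,q_j$ realizing at least $A_j/2$. Since $a_j\le2N_j$, we have $r_j/\varrho_j\to0$. By Lemma~\ref{c1a}, $\lambda_j=a_j/r_j\to0$. Move $p_j$ to the origin and dilate by $1/r_j$. By Lemma~\ref{c1a} the rescaled boundaries converge to $\W$. The function
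\[
p\mapsto r_j^{-1}\big(F_{P_j}(p_j\cdot\delta_{r_j}p)-F_{P_j}(p_j)\big)
\]
has $X_1$-derivative $1$, so it equals $F_{\tilde P_j}$, and $\tilde P_j\to0$ in $C^2_{\rm loc}$. The graph of $\tilde P_j$ is the rescaled graph of $P_j+F_{P_j}(p_j)$. Hence $|\M\tilde P_j|\le Cr_jN_j=o(\lambda_j)$.

By the choice of $p_j,q_j$, the functions $F_{\tilde P_j}/\lambda_j$ are uniformly $\frac12$-H\"older on the rescaled boundaries, in balls exhausting $\he^n$. A subsequence converges to a non-constant function $h$ with $|h(w)|\le C\|w\|^{1/2}$. By Lemma~\ref{linear} it is harmonic, which is impossible.
\end{proof}

\begin{pro}\label{smooth}
Let $E$ be a minimizer in $B_4$ which is $\ve$-flat there, with $\ve$ small enough. Then $\pp E\cap B_2$ is a $C^\infty$ hypersurface with horizontal normal $\nu$. Over $\W\cap B_1$ it is the graph of a function $\phi$ with $\M\phi=0$. For each $l$ we have $\|\phi\|_{C^l}\le C\ve$, provided that $\ve$ is small depending on $l$.
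\end{pro}
\begin{proof}
\emph{Step 1: approximate solutions.}
Fix $k\ge2$. Let $\mathcal P_k$ be the space of polynomials on $\W$ of homogeneous degree at most $k$ which vanish at $0$, normed by the largest coefficient. Let
\[
\V=\{P\in\mathcal P_k:\M P=O(\|w\|^{k-1})\text{ at }0\}.
\]
This is the zero set of the smooth map which sends $P$ to the Taylor polynomial of $\M P$ of homogeneous degree $k-2$. The differential of this map at $0$ is $L$. It is onto, as one sees by solving $LP=R$ recursively in powers of $y_1$. So near $0$ the set $\V$ is a manifold, tangent at $0$ to the harmonic polynomials. It is invariant under $P\mapsto P_r$. For $P\in\V$, the function $\M P$ is the Taylor remainder of $\M P-LP$. Hence
\begin{equation}\label{remainder}
|\M P(w)|\le C\|P\|^2\|w\|^{k-1}\qquad\text{for }P\in\V,\ \|P\|\le1,\ \|w\|\le2 .
\end{equation}

\emph{Step 2: improvement.}
There are $\theta\in(0,\frac14)$ and $\eta>0$ with the following property. Let $E$ be $\eta$-flat in $B_4$ with $0\in\pp E$. Let $P\in\V$ and $\lambda>0$ satisfy
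\begin{equation}\label{hyp}
\|P\|+\lambda\le\eta,\qquad|F_P|\le\lambda\text{ on }\pp E\cap B_1,\qquad|\M P|\le\eta\lambda\text{ on }\W\cap B_2 .
\end{equation}
Then there is $P'\in\V$ with
\begin{equation}\label{concl}
\|P'-P\|\le C\lambda,\qquad|F_{P'}|\le\lambda\theta^{k+\alpha}\text{ on }\pp E\cap B_\theta .
\end{equation}
Indeed, consider a sequence of such data with $\eta_j\to0$. By Lemmata~\ref{holder} and~\ref{linear}, a subsequence of $F_{P_j}/\lambda_j$ converges on $\W\cap B_{1/2}$ to a harmonic $h$ with $|h|\le1$ and $h(0)=0$. Its Taylor polynomial $H\in\mathcal P_k$ is harmonic, $\|H\|\le C$, and $|h-H|\le C\|w\|^{k+1}$. By Step 1 there are $P_j'=P_j+\lambda_j(H+o(1))\in\V$. They satisfy \eqref{concl} for large $j$, if $2C\theta^{1-\alpha}\le1$.

\emph{Step 3: iteration.}
Fix a point of $\pp E\cap B_2$. After a translation, a fixed dilation and a change of $\ve$ by a constant factor, this point is $0$ and $E$ is $\ve$-flat in every $B_r$ with $r\le4$. Starting from $P^0=0$, we construct $P^i\in\V$ with $\|P^i\|\le C\ve$ and $|F_{P^i}|\le\ve r^{k+\alpha}$ on $\pp E\cap B_r$, where $r=\theta^i$.

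After dilating by $1/r$, we apply Step 2 to $P^i_r$ with $\lambda=\ve r^{k-1+\alpha}$. This is allowed for small $\ve$, because $|\M P^i_r|\le C\ve^2r^k$ by \eqref{remainder}. Scaling back gives $P^{i+1}$ with $\|P^{i+1}-P^i\|\le C\lambda r^{1-k}=C\ve r^\alpha$. The limit $P$ satisfies $\|P\|\le C\ve$ and $|F_P(p)|\le C\ve\|p\|^{k+\alpha}$ on $\pp E\cap B_1$.

\emph{Step 4: conclusion.}
By the last estimate in Lemma~\ref{c1a}, $\pp E\cap B_2$ is the graph of a function $\phi$, and its points over $w$ and $w_0$ are at distance at most $C|w-w_0|^{1/2}$. Left translations act affinely on the coordinate $w$. So Step 3 with $k=2l$ gives, at each $w_0$, a polynomial with coefficients $O(\ve)$ which approximates $\phi$ within $C\ve|w-w_0|^{l+\alpha/2}$. By \cite{Cam}, $\phi\in C^l$ with the stated bound. Lemma~\ref{touch} gives $\M\phi=0$. Finally, by Lemma~\ref{c1a}, $E$ is arbitrarily flat in the direction $\nu(p)$ in small balls around $p$. So $\pp E$ is of class $C^l$ near $p$ for every $l$.
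\end{proof}

\begin{rem}\label{smp}
The difference of two smooth solutions $\phi\le\tilde\phi$ of $\M\phi=0$ solves a linear equation. Its principal part is a positive definite quadratic expression in the bracket generating fields $Z_1+\phi\,\pp_t,Z_2,\dots,Z_{2n-1}$. By Bony's maximum principle \cite{Bo}, if the solutions agree at one point of a connected domain, then they agree everywhere.
\end{rem}

\subsection{A Harnack inequality}
The point selection in the next proof is a standard device; compare \cite{PQS}.

\begin{lem}\label{harnack}
There is $c_1\in(0,1)$ with the following property. Let $E$ be a minimizer in $B(p,r)$ with $p\in\pp E$ and $E\subset\{x_1\le x_1(p)+\ve r\}$, where $\ve>0$ is small enough. Then $E\supset\{x_1<x_1(p)-2\ve r\}$ in $B(p,c_1r)$.
\end{lem}
\begin{proof}
Let $p=0$ and $r=1$. On $\pp E$ put $v=2\ve-x_1\ge\ve$ and
\[
\varrho(q)=\inf\{d(q,q'):q'\in\pp E,\ v(q')\ge2v(q)\}\ge\ve .
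\]
It suffices to prove $\varrho(0)\ge c_1$. Indeed, $\pp E$ then misses the convex set $B_{c_1}\cap\{x_1<-2\ve\}$, which lies in $E$ by (P1).

Suppose that $\ve_j\to0$ and $\varrho_j(0)\to0$. By (P2) and Lemma~\ref{halfspace}, a subsequence of $E_j$ converges to $\{x_1\le0\}$ in some ball $B_{8r_1}$. By Lemma~\ref{c1a}, $E_j$ is $o(1)$-flat at all scales below $r_1$ around all points of $\pp E_j\cap B_{r_1}$. Choose $p_j$ in this set at which $(r_1-\|q\|)/\varrho_j(q)$ is at least half its supremum. Put $r_j=\varrho_j(p_j)$ and $R_j=(r_1-\|p_j\|)/2$. Then $R_j/r_j\to\infty$, and $\varrho_j\ge r_j/4$ on $\pp E_j\cap B(p_j,R_j)$. Since $v_j$ doubles within distance $2r_j$ of $p_j$, flatness gives $v_j(p_j)=o(r_j)$.

Move $p_j$ to $0$ and dilate by $1/r_j$. The boundaries converge to $\W$. So each of their points in a fixed ball is joined to $0$ by a chain of boundedly many boundary points, with steps shorter than $1/4$. Hence $v_j/v_j(p_j)$ is locally bounded. By Proposition~\ref{harmonic}, a subsequence converges to a non-negative harmonic function on $\W$. It equals $1$ at $0$ and is at least $2$ somewhere, which is impossible.
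\end{proof}

In what follows $\ell(p)=\langle z,e\rangle$, where $e$ is a unit vector orthogonal to $e_1$.

\begin{lem}\label{chain}
There are $N\ge2$ and $c_2>0$ with the following property. Let $0<\tau\le\frac14$ and $0<\ve\le\tau^{2N}$. Let $E\subset\{x_1\le\ve\}$ be a minimizer in $B_2\cap\{\ell>\tau/2,\ |x_1|<\ell/10\}$. Suppose that $\overline E$ meets $\overline B_1\cap\{\ell\ge\tau,\ x_1\ge-\ve\}$. Then, for every $w\in\W\cap\overline B_1$ with $\ell(w)\ge\tau$,
\[
E\supset\{x_1<-\tau^{-N}\ve\}\quad\text{in }B(w,c_2\ell(w)).
\]
\end{lem}
\begin{proof}
Moving from the given point along $X_1$, we find $w_0\cdot s_0e_1\in\pp E$ with $|s_0|\le\ve$. Let $c_2=c_1/100$. Join $w_0$ to $w$ by points $w_0,\dots,w_k=w$ of $\W\cap B_{3/2}\cap\{\ell\ge\tau\}$ with $d(w_i,w_{i+1})\le c_2\ell(w_i)$ and $k\le C\log(1/\tau)$. To do so, move from both ends in the horizontal direction $e$ until $\ell\ge1/4$, and then use a segment.

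If $w_i\cdot s_ie_1\in\pp E$ and $|s_i|\le5^i\ve$, apply Lemma~\ref{harnack} at this point with radius $\ell(w_i)/20$. It gives $E\supset\{x_1<-5^{i+1}\ve\}$ in $B(w_i,2c_2\ell(w_i))$, and hence a boundary point over $w_{i+1}$ with $|s_{i+1}|\le5^{i+1}\ve$. For large $N$ we have $5^{k+1}\ve\le\tau^{-N}\ve\le\tau^N$, and the required smallness holds at every step.
\end{proof}

\section{The angle around the boundary}\label{sec:angle}
In this section and the next, $\Gamma$ and $\T$ are as in Theorem~\ref{main}, and we work in a small ball around a point $0\in\Gamma$. By (W) and (IF), we can write $\Gamma=\{f=0\}$, where $f=f_1+if_2\in C^{1,\alpha}_\he$ is smooth off $\Gamma$ and
\[
|\nabla^2f|\le C|f|^{\alpha-1}.
\]
Indeed, the Whitney extension of the $1$-jet along $\Gamma$ of a defining map differs from that map by $O(\dist(\cdot,\Gamma)^{1+\alpha})$, so it has the same zero set. After a linear change of $f$, the vectors $\nabla f_1(0),\nabla f_2(0)$ are orthonormal. We orient $S_0=\{f_2=0,\ f_1>0\}$ by $\nabla f_2$. By Stokes' Theorem \cite[Theorem 5.1]{DJNV}, and replacing $f$ by $\bar f$ if necessary, $\pp_c\curr{S_0}=\curr\Gamma$. Lemma~\ref{cycles} gives $\T=\curr{S_0}+Du_0$ with $u_0$ integer valued.

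\begin{defi}
The {\em angle} of $\T$ is $\Theta=\arg f-2\pi u_0$, where $\arg f\in[0,2\pi)$. The {\em cyclic cover} is the set of pairs $(p,\vt)$ with $\vt\in\R$ and $f(p)=|f(p)|e^{i\vt}\ne0$. In it we consider the set $\E=\{\vt\le\Theta(p)\}$.
\end{defi}

For every continuous local branch $\vt$ of the argument of $f$, the function $u=(\Theta-\vt)/2\pi$ is integer valued, and
\begin{equation}\label{lift}
\T=-Du .
\end{equation}
On the sheet $\vt+2\pi k$ of the cover, $\E$ is the set $\{u\ge k\}$. So $\E$ is a minimizer on every sheet, and $\T$ is the sum over the sheets of $-D\chi_\E$, without cancellation. Also, $\Theta$ is locally bounded off $\Gamma$. Every statement about upper bounds for $\Theta$ has a counterpart for lower bounds, obtained by passing to $\bar f$, $-\Theta$ and $-\T$.

For $p\in\Gamma$, {\em rescaling at $(p,r)$} means composing with $q\mapsto p\cdot\delta_rq$ and dividing $f$ by $r$. With $\delta=Cr^\alpha$, the rescaled map satisfies
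\begin{equation}\label{rescaled}
|\nabla^2f|\le\delta|f|^{\alpha-1},\qquad|f-\nabla f(0)z|\le\delta\qquad\text{in }B_2 .
\end{equation}

The next lemma bounds the angle near the contour by the angle away from it. No bound on the mass or on the number of turns is required.

\begin{lem}\label{barrier}
There are $\rho,\delta_0\in(0,\frac14)$ with the following property. Let $f\in C^1_\he(B_2;\C)$ be smooth off its zero set. Suppose that the singular values of $\nabla f$ lie in $[\frac12,2]$, and that $|\nabla^2f|\le\delta|f|^{\alpha-1}$ with $0<\delta\le\delta_0$. Let $\mathcal F$ be a subset of the cyclic cover which is a minimizer on every sheet, and on which $\vt$ is bounded above over compact subsets of $\{f\ne0\}$. Let $M^*\in\R$ and $M\in[M^*,+\infty]$. Suppose that, on $\overline{\mathcal F}$,
\[
\vt\le M\text{ over }\overline B_1,\qquad\vt\le M^*\text{ over }\overline B_1\cap\{|f|\ge\rho\}.
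\]
Then $\vt\le M^*+\frac12\min\{1,M-M^*\}+C\delta$ on $\overline{\mathcal F}$ over $B_{1/2}$.
\end{lem}
\begin{proof}
With a constant $C_1$ to be chosen, put
\[
\kappa=\min\{1,M-M^*\},\qquad\Lambda=C_1(\delta+\rho\kappa),\qquad a=M^*+2\Lambda .
\]
We will have $C_1\rho\le1/8$ and $C_1\delta_0\le1/8$, so that $\Lambda\le1/4$. Let $g(\theta)=\sin\theta$ for $|\theta|\le\pi/2$, and $g(\theta)=1$ for $\theta\ge\pi/2$. Fix a smooth $\zeta\ge0$ which vanishes on $B_{1/2}$ and equals $1$ on $\pp B_1$. Writing $r=|f|$, consider
\[
F=r\,g(\vt-a)+\Lambda r^{1+\alpha}-\rho(\kappa+\Lambda)\zeta
\]
on the part $K$ of $\overline{\mathcal F}$ where $p\in\overline B_1$, $r\le\rho$ and $\vt\ge a-\pi/2$. We claim that $F\le0$ on $K$. This gives $\vt\le a$ over $B_{1/2}$, and so proves the lemma.

We have $F\le0$ on each of the three boundary faces of $K$. Where $\vt=a-\pi/2$, we have $g=-1$. Where $r=\rho$, we have $g\le-\sin(2\Lambda)\le-\Lambda$. Over $\pp B_1$, we have $g\le\kappa$ and $\zeta=1$. Moreover $F\le2r$, and $K\cap\{r\ge\tau\}$ is compact for every $\tau>0$. So, if the claim fails, $F|_{\overline{\mathcal F}}$ has a local maximum at a point of $K$ outside these faces.

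If $\vt-a=\pi/2$ at this point, replace $g$ by the sine; the point is still a local maximum. We may thus write $F=G\circ f-\rho(\kappa+\Lambda)\zeta$ near it. Here $G(\xi)$ is the sum of $\Lambda|\xi|^{1+\alpha}$ and of either a linear function of norm one or $|\xi|$. In both cases the Euclidean derivatives of $G$ satisfy
\[
\tfrac12\le|G'|\le\tfrac32,\qquad G''\ge\alpha\Lambda r^{\alpha-1}\operatorname{Id}.
\]
For small $\rho$ it follows that $\nabla F\ne0$, so the point lies on $\pp\mathcal F$. The hyperplane $(\nabla F)^\perp$ contains a unit vector $v$ of the two-dimensional space $(\ker\nabla f)^\perp$, and $|\nabla f\,v|\ge1/2$. Since $\A F$ is the trace of $\nabla^2F$ on this hyperplane,
\[
\A F\ge\Big(\frac\alpha4\Lambda-C\delta\Big)r^{\alpha-1}-C\rho(\kappa+\Lambda).
\]
This is positive if we first choose $C_1$ large and then $\rho$ small. It contradicts Lemma~\ref{touch}.
\end{proof}

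Applying the lemma with $M=+\infty$ after rescaling, we see that $\Theta$ is bounded near $0$. We put
\[
a^+=\lim_{r\to0}\esup_{B_r}\Theta,\qquad a^-=\lim_{r\to0}\einf_{B_r}\Theta .
\]
Since $f$ is an open map, $a^+-a^-\ge2\pi$.

\begin{lem}\label{integer}
We have $a^+-a^-=2\pi\mu$ for an integer $\mu\ge1$.
\end{lem}
\begin{proof}
Let $f_\infty=\nabla f(0)z$. By (P2), every sequence $\Theta\circ\delta_{r_j}$ with $r_j\to0$ has a subsequence converging in $L^1_{\rm loc}$ to a determination $\Theta_\infty$ of the argument of $f_\infty$. We call $\Theta_\infty$ a blow-up. It defines a set $\E_\infty$ and, by \eqref{lift}, a current $\T_\infty$ on $\{f_\infty\ne0\}$. Over compact subsets of $\{f_\infty\neq0\}$, we identify the cyclic covers by means of nearby branches of the argument. By a diagonal argument, a blow-up of a blow-up is a blow-up.

\emph{Step 1: extremal half-hyperplanes.}
Let $\mathcal F$ be a set as in Lemma~\ref{barrier}, for $f$ or for $f_\infty$. Suppose that the supremum of $\vt$ on $\overline{\mathcal F}$ over $B_r$ tends to $b\in\R$ as $r\to0$. We claim that every blow-up of $\mathcal F$ coincides with $\{\vt\le b\}$ near the half-hyperplane $\{\vt=b\}$.

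The blow-up is contained in $\{\vt\le b\}$. Its closure meets $\{\vt=b\}$ over $\overline B_1\cap\{|f_\infty|\ge\rho\}$. Otherwise Lemma~\ref{barrier} would apply to the rescaled sets with $M^*=b-\eta$ and $M=b+o(1)$, for some $\eta>0$, and would give $b\le b-\eta/2$. The claim follows from Lemma~\ref{halfspace} and connectedness.

In particular $\E_\infty$ coincides with $\{\vt\le a^+\}$ near $\{\vt=a^+\}$. By symmetry, it coincides with $\{\vt\le a^-+2\pi\}$ near $\{\vt=a^-+2\pi\}$.

\emph{Step 2: if $V$ is a wedge with edge $\{f_\infty=0\}$ and $-D\chi_V\preceq\T_\infty$, then $V$ is a half-space.}
Let $\T_j$ be the rescaled currents. By \eqref{lift}, away from the edge we have $\T_\infty=\T_j+Dv_j$ with $v_j\to0$ in $L^1_{\rm loc}$. Let $V'$ be a set of locally finite perimeter which equals $V$ outside a compact set, and put $v=\chi_V-\chi_{V'}$. Let $\zeta$ be the product of two cut-off functions. The first has compact support and equals $1$ near $\spt v$. The second vanishes where $|f_\infty|\le\tau$, equals $1$ where $|f_\infty|\ge2\tau$, and has gradient $O(1/\tau)$. Since the edge has codimension two, $\int|v||\nabla\zeta|=O(\tau)$. Apply Lemma~\ref{cutoff} to $\T_j$ and $v_j+v$, and let $j\to\infty$:
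\[
\int\zeta\,d|\T_\infty|\le\int\zeta\,d|\T_\infty+Dv|+O(\tau).
\]
Since $-D\chi_V\preceq\T_\infty$, this yields $\int\zeta\,d|D\chi_V|\le\int\zeta\,d|D\chi_{V'}|+O(\tau)$. Letting $\tau\to0$, we see that $V$ is a minimizer, hence a half-space.

\emph{Step 3: conclusion.}
Suppose that $a^+\not\equiv a^-$ modulo $2\pi$, so that $a^-+2\pi<a^+$. Take a blow-up and put $\mathcal F=\{\vt\le a^+\}\setminus\E_\infty$. By Step 1, $-D\chi_{\mathcal F}\preceq D\chi_{\E_\infty}$, so $\mathcal F$ is a minimizer on every sheet. Its closure contains $\{\vt=a^-+2\pi\}$. So Step 1 applies to $\mathcal F$, with some $b\le a^+$.

Blow up once more. We obtain a blow-up $\E'_\infty$ of $\E$ for which $\{\vt\le a^+\}\setminus\E'_\infty$ coincides with $\{\vt\le b\}$ near $\{\vt=b\}$. Step 1 for $\E'_\infty$ forces $b<a^+$. Thus $\pp\E_\infty'$ contains the half-hyperplanes at angles $a^+$ and $a^-+2\pi$, with outer normal towards increasing $\vt$, and the one at angle $b$, with the opposite normal. There is no cancellation between sheets, so $b\not\equiv a^\pm$. One of $a^+,a^-$, call it $a$, is not congruent to $b+\pi$. The wedge $V$ swept counterclockwise from $b$ to $a$ satisfies $-D\chi_V\preceq\T'_\infty$ and is not a half-space. This contradicts Step 2.
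\end{proof}

We now replace $f$ by $e^{-ia^+}f$ and $\Theta$ by $\Theta-a^+$, and we rotate $\he^n$. This preserves \eqref{lift}, and we obtain
\[
a^+=0,\qquad a^-=-2\pi\mu,\qquad\nabla f_2(0)=e_1,\qquad\nabla f_1(0)=e .
\]
We keep the notation $S_0=\{f_2=0,\ f_1>0\}$ for the new $f$. On $U=\{f_1>0\}$ we use the branch $\vt\in(-\frac\pi2,\frac\pi2)$. Near $0$ the corresponding function $u$ takes values in $\{-\mu,\dots,0\}$. We introduce its two extreme level sets
\[
E^+=\{u\ge0\}\subset E^-=\{u>-\mu\},
\]
which are minimizers in $U$. For $p\in\Gamma$ we put
\[
M^+(p,r)=\esup_{B(p,r)}\Theta,\qquad M^-(p,r)=\einf_{B(p,r)}\Theta+2\pi\mu .
\]
By definition,
\begin{equation}\label{onesided}
E^+\subset\{\vt\le M^+(p,r)\},\qquad E^-\supset\{\vt<M^-(p,r)\}\qquad\text{in }U\cap B(p,r).
\end{equation}
We call $p$ {\em saturated} if $M^-(p,r)\le M^+(p,r)$ for all small $r$. The origin is saturated.

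\begin{lem}\label{decay}
There are $r_0>0$ and $\beta\in(0,\alpha)$ such that $M^+(p,r)-M^-(p,r)\le Cr^\beta$ for all saturated $p\in B_{r_0}$ and all $r\le r_0$.
\end{lem}
\begin{proof}
Put $\omega(r)=M^+(p,r)-M^-(p,r)$, and write $M^\pm=M^\pm(p,2r)$ and $\omega=\omega(2r)$. Both $M^+$ and $M^-$ lie between $M^-(0,3r_0)$ and $M^+(0,3r_0)$, so they are small if $r_0$ is small. It suffices to prove that, for a fixed $\kappa\in(0,1)$,
\begin{equation}\label{step}
\omega(r/2)\le(1-\kappa/2)\,\omega(2r)+Cr^\alpha .
\end{equation}
Rescale at $(p,r)$ and let $K=\overline B_1\cap\{|f|\ge\rho\}$. If $\vt\le M^+-\kappa\omega$ on $\overline{E^+}\cap K$, then \eqref{step} follows from Lemma~\ref{barrier}. By symmetry, it also follows if $\vt\ge M^-+\kappa\omega$ on the closure of $U\setminus E^-$ in $U\cap K$.

Suppose that neither holds. By \eqref{rescaled}, the level sets $\{\vt=M^\pm\}$ lie within $C\delta$ of vertical hyperplanes through $0$ which are close to $\W$. In coordinates adapted to these hyperplanes, apply Lemma~\ref{chain} to $E^+$ and to $U\setminus E^-$, with $\tau=\rho/2$ and $\ve=C(\kappa\omega+\delta)$. Its hypotheses hold by \eqref{onesided} and our assumption. In a ball of fixed radius around the point $e/2$, we get
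\[
\{\vt<M^+-C_2(\kappa\omega+\delta)\}\subset E^+\subset E^-\subset\{\vt\le M^-+C_2(\kappa\omega+\delta)\},
\]
with $C_2\ge1$ independent of $\kappa$. Hence $\omega\le2C_2(\kappa\omega+\delta)$. For $\kappa=1/(4C_2)$ this gives $\omega\le4C_2\delta$, and \eqref{step} holds again.
\end{proof}

\section{Construction of a hypersurface with boundary}\label{sec:sheet}
The hypersurface we are looking for is
\[
S=U\cap\pp E^+\cap\pp E^- .
\]
We first have to show that the two extreme sheets touch.

\begin{lem}\label{hopf}
The origin belongs to $\overline S$.
\end{lem}
\begin{proof}
\emph{Step 1: both sheets are graphs over a $C^{1,\gamma}_\he$ domain.}
Let $\gamma=\beta/(4N+4)$, with $N$ from Lemma~\ref{chain}. For small $R$ put
\[
\Omega=\{w\in\W:0<\|w\|\le R,\ \ell(w)\ge\|w\|^{1+\gamma}\}.
\]
Given $w\in\Omega$, rescale at $(0,r)$ with $r=\|w\|$. By Lemma~\ref{decay}, $0\le M^+(0,r/2)\le M^+(0,2r)\le Cr^\beta$. By Lemma~\ref{barrier}, $\overline{E^+}$ must then contain a point of $\overline B_1\cap\{|f|\ge\rho\}$ with $\vt\ge-Cr^\beta$. So Lemma~\ref{chain} applies to $E^+$ with $\tau=r^\gamma$ and $\ve=Cr^\beta$. By symmetry it also applies to $U\setminus E^-$.

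We return to the original scale. Since $\tau^{-N-1}\ve=Cr^{3\beta/4}$, both $E^+$ and $E^-$ are $\ell(w)^\gamma$-flat in $B(w,c_2\ell(w))$. By Proposition~\ref{smooth}, their boundaries contain the graphs of smooth solutions $\phi^+\le\phi^-$, defined near $\Omega$. The difference $g=\phi^--\phi^+$ satisfies $0\le g\le C\ell^{1+\gamma}$. As $R$ is arbitrarily small, it suffices to show that $g$ has a zero in $\Omega$.

\emph{Step 2: a Hopf barrier.}
Suppose that $g>0$ on $\Omega$. The function
\[
v=\ell+\ell^{1+\gamma/2}-2\|w\|^{1+\gamma}
\]
satisfies $v\le2\ell$, and $v\le0$ where $\ell=\|w\|^{1+\gamma}$. Choose $\lambda>0$ with $\lambda v\le g$ on $\Omega\cap\pp B_R$. Along the ray in the direction $e$ we have $v/\ell\to1$ and $g/\ell\to0$. Therefore $(\lambda v-g)/\ell^{1/2}$ has a positive supremum $\lambda'$. This quotient is at most $2\lambda\ell^{1/2}$, so the supremum is attained, at an interior point $w_0$ of $\Omega$. The function $\psi=\lambda v-\lambda'\ell^{1/2}$ touches $g$ from below at $w_0$. With $r=\ell(w_0)$, we have $\lambda'r^{1/2}\le2\lambda r$.

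Put $\tilde\psi(w)=r^{-1}\psi(w_0\cdot\delta_rw)$, and define $\tilde g$ and $\tilde\phi^\pm$ in the same way. The $2$-jet of $\tilde\psi$ at $0$ is $O(\lambda)$. By Proposition~\ref{smooth}, those of $\tilde\phi^\pm$ are $O(r^\gamma)$. Let $\tilde L$ be the average of the linearizations of $\M$ along the segment from $\tilde\phi^+$ to $\tilde\phi^-$. It is degenerate elliptic, it annihilates $\tilde g$, and its coefficients at $0$ differ from those of $L$ by $O(r^\gamma)$. Now $L\ell^a=a(a-1)\ell^{a-2}$, and $|L\|w\|^{1+\gamma}|\le C\ell^{\gamma-1}$. Hence, at $0$,
\[
0=\tilde L\tilde g\ge\tilde L\tilde\psi\ge L\tilde\psi-C\lambda r^\gamma\ge\lambda\Big(\frac\gamma2r^{\gamma/2}-Cr^\gamma\Big).
\]
This is impossible for small $R$.
\end{proof}

\begin{pro}\label{sheet}
Near $0$, the set $S$ is a $C^{1,\beta}_\he$ hypersurface with boundary $\Gamma$, and it is smooth off $\Gamma$. If it is oriented by the outer normal of $E^+$, then $\pp_c\curr S=\curr\Gamma$ and $\T\res S=\mu\curr S$. If $\mu=1$, then $\T=\curr S$ near $0$.
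\end{pro}
\begin{proof}
In this proof $o(1)$ denotes a quantity which is small when the points involved are close to $0$. By \eqref{onesided},
\begin{equation}\label{wedge}
M^-(p,r)\le\vt\le M^+(p,r)\quad\text{on }S\cap B(p,r),\qquad\text{for all }p\in\Gamma .
\end{equation}

\emph{Step 1: the sheets coincide near $S$.}
Let $q\in S$. By \eqref{onesided} and \eqref{wedge} with $p=0$, in a ball $B(q,c|f(q)|)$ we have
\[
E^+\subset\{x_1\le x_1(q)+o(1)|f(q)|\},\qquad U\setminus E^-\subset\{x_1\ge x_1(q)-o(1)|f(q)|\}.
\]
By Lemma~\ref{harnack}, both $E^+$ and $E^-$ are $o(1)$-flat in a smaller ball. By Proposition~\ref{smooth} their boundaries are smooth graphs there, which are ordered and meet at $q$. Remark~\ref{smp} gives a small $c_3>0$ such that
\begin{equation}\label{coincide}
E^+=E^-\text{ in }B(q,c_3|f(q)|),\text{ and this set is $o(1)$-flat there.}
\end{equation}

\emph{Step 2: $S$ reaches every point of $\Gamma$ near $0$.}
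Let $G$ be the set of $p\in S_0$ with $\dist(p,S)\le\frac{c_3}4|f(p)|$. Let $p\in G$, and let $q\in S$ be a nearest point. Since $f_2(p)=0$ and $\vt(q)=o(1)$, we have $|x_1(p)-x_1(q)|=o(1)|f(p)|$. So \eqref{coincide} gives $\dist(p,S)=o(1)|f(p)|$. Near $0$, the set $G$ is therefore both open and closed in $S_0$.

From a point $q\in S$ one reaches $S_0$ by moving a distance $o(1)|f(q)|$ along $X_1$. So $G$ accumulates at $0$, by Lemma~\ref{hopf}. By (IF), $G=S_0$ near $0$. Consequently, for $p\in\Gamma$ near $0$ and small $r$,
\begin{equation}\label{cork}
S\cap B(p,r)\text{ contains a point with }|f|\ge cr .
\end{equation}
Since $S$ is closed in $U$ and $\vt=o(1)$ on $S$, we obtain $\overline S\setminus S=\Gamma$ near $0$.

By \eqref{wedge} and \eqref{cork}, all points $p\in\Gamma$ near $0$ are saturated. By Lemma~\ref{decay}, the nested intervals $[M^-(p,r),M^+(p,r)]$ shrink to a point $a(p)=o(1)$, at the rate $r^\beta$. Let $\nu(p)$ be the normalized horizontal gradient of $\operatorname{Im}(e^{-ia(p)}f)$ at $p$. Then \eqref{wedge} and Taylor's formula give
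\begin{equation}\label{star}
|\langle\nu(p),z(q)-z(p)\rangle|\le Cd(p,q)^{1+\beta}\qquad\text{for }p\in\Gamma,\ q\in\overline S .
\end{equation}

\emph{Step 3: Whitney's conditions.}
For $q\in S$, let $\nu(q)$ be the outer normal of $E^+$. We check \eqref{whitney} on $\overline S$ near $0$. Let $q\in S$, and let $p\in\Gamma$ satisfy $d(p,q)\le C|f(q)|$. By \eqref{coincide} and \eqref{star}, $E^+$ is $C|f(q)|^\beta$-flat in the direction $\nu(p)$ in $B(q,c_3|f(q)|)$. By Lemma~\ref{c1a},
\[
|\nu(q)-\nu(p)|\le C|f(q)|^\beta,
\]
and \eqref{whitney} holds for pairs of points in $S\cap B(q,c|f(q)|)$. Given $p,p'\in\Gamma$, apply this to the point $q$ provided by \eqref{cork} with $r=d(p,p')$. We get $|\nu(p)-\nu(p')|\le Cd(p,p')^\beta$. All remaining pairs $q,q'\in\overline S$ satisfy $|f(q)|+|f(q')|\le Cd(q,q')$. For them, \eqref{whitney} follows from these estimates and \eqref{star}, by passing to nearest points of $\Gamma$.

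\emph{Step 4: conclusion.}
By (W), there is $F\in C^{1,\beta}_\he$ with $F=0$ and $\nabla F=\nu$ on $\overline S$ near $0$. We have $\nabla F(0)=e_1$ and $\nabla f_1(0)=e$. By (IF), in a suitable neighbourhood of $0$ the hypersurface $\{F=0,\ f_1>0\}$ is connected. The set $S$ is non-empty and closed in it. It is also open in it, by \eqref{coincide} and Proposition~\ref{smooth}. Hence $S=\{F=0,\ f_1>0\}$ near $0$.

The orientation induced on $\Gamma$ depends only on the orientation of $\nabla f_1\wedge\nabla F$. This is that of $\nabla f_1\wedge\nabla f_2$, which did not change when $f$ was multiplied by a unit constant. So Stokes' Theorem gives $\pp_c\curr S=\curr\Gamma$. By \eqref{coincide}, $u$ jumps from $0$ to $-\mu$ across $S$, so $\T\res S=\mu\curr S$.

Finally let $\mu=1$. Then $E^+=E^-$ and $\T=-D\chi_{E^+}=\curr S$ in $U$. Moreover $-2\pi-o(1)\le\Theta\le o(1)$, so $\Theta$ is continuous near every point outside $U\cup\Gamma$, and $\T$ vanishes there.
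\end{proof}

\begin{pro}\label{higher}
Near $0$, the hypersurface with boundary $S$ is of class $C^{1,\alpha}_\he$. If $\Gamma$ is $C^\infty$, then $S$ is $C^\infty$ up to $\Gamma$.
\end{pro}
\begin{proof}
We follow the proof of Proposition~\ref{smooth} and use its notation. Let $k=1$ or, if $\Gamma$ is smooth, let $k\ge2$ be arbitrary. Fix $p\in\Gamma$ near $0$; all constants will be uniform in $p$. After an isometry, $p=0$ and the tangent half-hyperplane of $S$ is $\W\cap\{\ell\ge0\}$, for a suitable $e$. Put $\W_0=\W\cap\{\ell=0\}$. Let $S_r$ and $\Gamma_r$ be the dilations of $S$ and $\Gamma$ by $1/r$.

\emph{Step 1: approximate solutions.}
Let $\mathcal H\subset\mathcal P_k$ be the space of harmonic polynomials vanishing on $\W_0$. For $k=1$ put $\V(r)=\mathcal H=\R\ell$; note that $\M$ vanishes on this space. For $k\ge2$ put
\[
\V(r)=\{P\in\V:F_P(q)=O(\|q\|^{k+1})\text{ on }\Gamma_r\}.
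\]
In this case, in the coordinates $q=w''\cdot\ell e\cdot se_1$ with $w''\in\W_0$, the contour $\Gamma_r$ is the graph of a map $\xi_r:w''\mapsto(\ell,s)$ whose $C^{k+1}$ norm is $O(r)$. So $\V(r)$ is the zero set of a map which is smooth in $P$ and in the $k$-jet of $\xi_r$ at $0$. At $P=0$, $\xi_r=0$, its differential in $P$ is $P\mapsto(LP,-P|_{\W_0})$. This is onto, by recursion in powers of $\ell$. Hence near $0$ the set $\V(r)$ is a manifold, which converges to $\mathcal H$ in $C^1$ as $r\to0$.

In both cases, $P\mapsto P_\theta$ maps $\V(r)$ onto $\V(\theta r)$. By Taylor's formula,
\begin{equation}\label{oncontour}
|F_P(q)|\le Cr^\alpha\|q\|^{k+\alpha}\quad\text{on }\Gamma_r\cap B_1,\qquad\text{for }P\in\V(r),\ \|P\|\le1 .
\end{equation}

\emph{Step 2: improvement.}
We claim that, for suitable $\theta$ and $\eta$, \eqref{hyp} implies \eqref{concl} with $\overline{S_r}$ and $\V(r)$ in place of $\pp E$ and $\V$, provided that also $r\le\eta$ and $|F_P|\le\eta\lambda$ on $\Gamma_r\cap B_1$.

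Take a sequence of such data with $\eta_j\to0$. We may assume that the vectors $e$ converge. Put $g_j=F_{P_j}/\lambda_j$. Since $\curr S\preceq\T$, away from the contour $S$ is locally the boundary of a minimizer. By Lemmata~\ref{holder} and~\ref{linear}, a subsequence of $g_j$ converges on $\W\cap B_1\cap\{\ell>0\}$ to a harmonic $h$ with $|h|\le1$.

For $w_0\in\W_0\cap\overline B_{1/2}$ let $\psi=512\|w_0^{-1}\cdot w\|^4+A(\ell-\ell^2)$, with $A$ so large that $L\psi<0$ on $\W\cap\overline B(w_0,1/4)$. Then $|g_j|\le\psi+o(1)$ on $\overline{S_{r_j}}\cap\overline B(w_0,1/4)$. Otherwise $\pm g_j-\psi$ would have maxima bounded below by a positive constant. These cannot be attained on the contour or on the sphere, and this contradicts Lemma~\ref{linear}. Thus $h$ extends continuously by $0$ to $\W_0\cap\overline B_{1/2}$, and $g_j\to h$ up to this set.

Since $\W_0$ is non-characteristic for $L$, a harmonic function in a half-ball which vanishes on $\W_0$ is smooth up to $\W_0$, and its derivatives in a smaller half-ball are bounded in terms of its supremum \cite{KN,BGM}. The bounds are uniform in the unit vector $e$. The Taylor polynomial $H\in\mathcal P_k$ of $h$ therefore lies in $\mathcal H$, with $\|H\|\le C$ and $|h-H|\le C\|w\|^{k+1}$. By Step 1 there are $P'_j=P_j+\lambda_j(H+o(1))\in\V(r_j)$, and the claim follows.

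\emph{Step 3: iteration.}
Fix a small $\ve$. Then fix $r$ with $r^\alpha\le\ve^2$, and so small that some $P^0\in\V(r)$ satisfies $\|P^0\|\le\ve$ and $|F_{P^0}|\le\ve$ on $\overline{S_r}\cap B_1$. Iterate as in Step 3 of Proposition~\ref{smooth}. At the $i$-th stage $\lambda=\ve\theta^{i(k-1+\alpha)}$. By \eqref{oncontour}, the rescaled polynomial satisfies $|F_P|\le C\ve\lambda$ on the contour, so the additional hypothesis holds. We obtain $P\in\mathcal P_k$ with
\begin{equation}\label{expansion}
\|P\|\le C,\qquad|F_P(q)|\le C\|q\|^{k+\alpha}\quad\text{on }\overline S\text{ near }p .
\end{equation}

\emph{Step 4: conclusion.}
For $k=1$, \eqref{expansion} is \eqref{star} with $\alpha$ in place of $\beta$. Steps 3 and 4 of Proposition~\ref{sheet} then give the first assertion.

Let $\Gamma$ be smooth. Fix $l\geq1$ and take $k=4l$. Let $q\in S$ be close to $\Gamma$, let $p\in\Gamma$ be a nearest point, and put $r=d(p,q)$. In the coordinates above, $S$ is the graph of a function $\phi$ in $B(q,cr)$. By Proposition~\ref{smooth} and \eqref{expansion}, on a ball of fixed radius $\phi_r-P_r$ is bounded in $C^{2l}$ and is $O(r^{k-1})$. By interpolation its $C^l$ norm is $O(r^{(k-1)/2})$. Scaling back costs at most a factor $r^{1-2l}$. So the derivatives of $\phi$ of order at most $l$ at the projection of $q$ are bounded independently of $q$.

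The isometries that we used form a relatively compact family, and the normal of $S$ stays close to $e_1$. Hence, in the original coordinates, $S$ is the graph of a function with bounded derivatives of every order. Its domain is one side of the projection of $\Gamma$, which is a smooth hypersurface of $\W$. This proves the second assertion.
\end{proof}

\section{Proof of the boundary regularity theorem}\label{sec:proof}
It remains to identify $\T-\mu\curr S$ when $\mu\ge2$. The following decomposition is the analogue of White's \cite{Wh}.

\begin{lem}\label{split}
Let $\mathsf R$ be integer rectifiable with $\pp_c\mathsf R=k\curr\Gamma$, where $k\ge1$ is an integer. Near a point of $\Gamma$ we have $\mathsf R=\sum_{i=0}^{k-1}\mathsf R_i$, where the $\mathsf R_i$ are integer rectifiable, $\pp_c\mathsf R_i=\curr\Gamma$ and $|\mathsf R|=\sum|\mathsf R_i|$.
\end{lem}
\begin{proof}
Write $\mathsf R=k\curr{S_0}+Dv$ with $v$ integer valued, and put $\mathsf R_i=\curr{S_0}+D\lfloor(v+i)/k\rfloor$. These currents add up to $\mathsf R$. Locally off $\Gamma$ we have $\curr{S_0}=Dv_0$ with $v_0$ integer valued. With $\tilde v=v+kv_0$, we then have $\mathsf R=D\tilde v$ and $\mathsf R_i=D\lfloor(\tilde v+i)/k\rfloor$. The masses add up by the coarea formula.
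\end{proof}

\begin{lem}\label{pair}
Let $S,S'$ be oriented $C^1_\he$ hypersurfaces with boundary $\Gamma$ near $0\in\Gamma$, which induce opposite orientations on $\Gamma$. Suppose that $\mathsf Z=\curr S+\curr{S'}$ is area-minimizing and that $\curr S\preceq\mathsf Z$. Then, near $0$, $\mathsf Z=-D\chi_G$ for a minimizer $G$ whose boundary is smooth and has no characteristic points.

If $\mathsf Z_1,\mathsf Z_2$ are two such currents with a summand in common, and $\mathsf Z_1+\mathsf Z_2$ is area-minimizing, then $\mathsf Z_1=\mathsf Z_2$ near $0$.
\end{lem}
\begin{proof}
By Stokes' Theorem $\mathsf Z$ is a cycle. So near $0$ it is a finite sum, without cancellation, of currents $-D\chi_G$, where $G$ is a minimizer with $0\in\pp G$. The boundary of any blow-up of such a set $G$ contains $0$ and lies in the union of the tangent half-hyperplanes of $S$ and $S'$. The blow-up is thus a minimizing wedge, hence a half-space. By (P2) and Proposition~\ref{smooth}, $\pp G$ is smooth and non-characteristic near $0$. Each such $G$ has perimeter $(1+o(1))\sigma(\W\cap B_r)$ in $B_r$, while each of $S,S'$ has half this measure. So there is exactly one $G$.

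In the second statement, $G_1$ and $G_2$ have the same tangent half-space at $0$, because of the common summand. The sets $G_1\cap G_2\subset G_1\cup G_2$ are level sets of $\chi_{G_1}+\chi_{G_2}$, so they are minimizers, and they have this tangent half-space too. By Proposition~\ref{smooth} and Remark~\ref{smp} they coincide near $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We work near a point $0\in\Gamma$, with $S$ and $\mu$ given by Proposition~\ref{sheet}. If $\mu=1$, then (i) holds by Propositions~\ref{sheet} and~\ref{higher}.

Let $\mu\ge2$ and put $\mathsf R=\T-\mu\curr S$. Then
\[
\mathsf R\preceq\T,\qquad|\mathsf R|(S)=0,\qquad\pp_c\mathsf R=-(\mu-1)\curr\Gamma .
\]
By Lemma~\ref{split}, applied to the opposite orientation of $\Gamma$, the current $\mathsf R$ is a sum without cancellation of $\mu-1$ area-minimizing currents $\mathsf R_i$ with boundary $-\curr\Gamma$. Proposition~\ref{sheet} provides, for each $\mathsf R_i$, a hypersurface $S_i$ and an integer $\mu_i\ge1$.

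Suppose that some $\mu_i\ge2$. Apply Lemma~\ref{split} and Proposition~\ref{sheet} to $\mathsf R_i-\mu_i\curr{S_i}$. We find a hypersurface $\tilde S$ with $\pp_c\curr{\tilde S}=\curr\Gamma$ and $\curr{\tilde S}\preceq\mathsf R_i-\mu_i\curr{S_i}$. Then
\[
(\curr S+\curr{S_i})+(\curr{\tilde S}+\curr{S_i})\preceq\T,
\]
with no cancellation among the four terms. Lemma~\ref{pair} gives $\curr{\tilde S}=\curr S$ near $0$, which contradicts $|\mathsf R|(S)=0$.

So every $\mu_i$ equals $1$, and $\mathsf R_i=\curr{S_i}$ near $0$. For $i\ne j$ we have $(\curr S+\curr{S_i})+(\curr S+\curr{S_j})\preceq\T$, since $\mu\ge2$. By Lemma~\ref{pair}, all the $S_i$ coincide near $0$ with one hypersurface $S'$, and $S\cup\Gamma\cup S'$ is the smooth, non-characteristic boundary of a minimizer. This is (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{plateau}]
We first construct a competitor. Cover $\he^n$ by a locally finite family of balls $U_i$, each carrying an integer rectifiable current $\mathsf S_i$ with $\pp_c\mathsf S_i=\curr\Gamma$ in $U_i$. This is possible by Stokes' Theorem. By Lemma~\ref{cycles}, $\mathsf S_i-\mathsf S_j=Du_{ij}$ on $U_i\cap U_j$, with $u_{ij}=-u_{ji}$ integer valued. The constants $u_{ij}+u_{jk}+u_{ki}$ form a \v Cech cocycle of a good cover. Since $H^2(\R^{2n+1};\Z)=0$, we may assume that they vanish. Take a subordinate partition of unity $(\zeta_k)$ and put $u_i=\lfloor\theta+\sum_k\zeta_ku_{ik}\rfloor$. For almost every $\theta\in(0,1)$ these functions are in $BV_{\rm loc}$, and $u_i-u_j=u_{ij}$. So the currents $\mathsf S_i-Du_i$ glue to a current with boundary $\curr\Gamma$. The complement of a large ball is simply connected, so there this current equals $Du$ with $u$ integer valued. We subtract $D\lfloor\theta'+\zeta u\rfloor$, where $\theta'\in(0,1)$ is generic and the cut-off $\zeta$ vanishes near the ball and equals $1$ near infinity. The result is a compactly supported competitor $\T_0$.

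By Lemma~\ref{cycles}, all competitors have the form $\T_0+Dv$ with $v\in BV_{\rm loc}(\he^n;\Z)$. Compactness in $BV_{\rm loc}$, modulo integer constants, and lower semicontinuity give one of least mass. Any such $\T$ is area-minimizing and has finite mass, so it has compact support by (P1).

Let $p$ be a maximum point of $|z|^2$ on $\spt\T$. Since $\A|z|^2=2(2n-1)>0$, Lemma~\ref{touch} shows that $p\in\Gamma$ and that (ii) fails at $p$. The two alternatives of Theorem~\ref{main} split $\Gamma$ into disjoint open sets. As $\Gamma$ is connected, (i) holds everywhere.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Al} {\sc Allard, W.~K.} On the first variation of a varifold: boundary behavior. {\em Ann. of Math. 101} (1975), 418--446.
\bibitem{BGM} {\sc Banerjee, A., Garofalo, N., and Munive, I.~H.} Higher order boundary Schauder estimates in Carnot groups. arXiv:2210.12950.
\bibitem{BLU} {\sc Bonfiglioli, A., Lanconelli, E., and Uguzzoni, F.} {\em Stratified Lie groups and potential theory for their sub-Laplacians}. Springer, 2007.
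\bibitem{Bo} {\sc Bony, J.-M.} Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es. {\em Ann. Inst. Fourier 19} (1969), 277--304.
\bibitem{BM} {\sc Brezis, H., and Mironescu, P.} {\em Sobolev maps to the circle}. Birkh\"auser, 2021.
\bibitem{Caf} {\sc Caffarelli, L.~A.} Interior a priori estimates for solutions of fully non-linear equations. {\em Ann. of Math. 130} (1989), 189--213.
\bibitem{Cam} {\sc Campanato, S.} Propriet\`a di una famiglia di spazi funzionali. {\em Ann. Scuola Norm. Sup. Pisa 18} (1964), 137--160.
\bibitem{CCM} {\sc Capogna, L., Citti, G., and Manfredini, M.} Smoothness of Lipschitz minimal intrinsic graphs in Heisenberg groups $\he^n$, $n>1$. {\em J. Reine Angew. Math. 648} (2010), 75--110.
\bibitem{CHY} {\sc Cheng, J.-H., Hwang, J.-F., and Yang, P.} Existence and uniqueness for $p$-area minimizers in the Heisenberg group. {\em Math. Ann. 337} (2007), 253--293.
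\bibitem{DJNV} {\sc Di Marco, M., Julia, A., Nicolussi Golo, S., and Vittone, D.} Submanifolds with boundary and Stokes' Theorem in Heisenberg groups. arXiv:2403.18675.
\bibitem{FP} {\sc Franchi, B., and Pansu, P.} Currents in Heisenberg groups. arXiv:2511.18895.
\bibitem{FSSC01} {\sc Franchi, B., Serapioni, R., and Serra Cassano, F.} Rectifiability and perimeter in the Heisenberg group. {\em Math. Ann. 321} (2001), 479--531.
\bibitem{FSSC07} {\sc Franchi, B., Serapioni, R., and Serra Cassano, F.} Regular submanifolds, graphs and area formula in Heisenberg groups. {\em Adv. Math. 211} (2007), 152--203.
\bibitem{HS} {\sc Hardt, R., and Simon, L.} Boundary regularity and embedded solutions for the oriented Plateau problem. {\em Ann. of Math. 110} (1979), 439--486.
\bibitem{JNV} {\sc Julia, A., Nicolussi Golo, S., and Vittone, D.} Area of intrinsic graphs and coarea formula in Carnot groups. {\em Math. Z. 301} (2022), 1369--1406.
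\bibitem{KN} {\sc Kohn, J.~J., and Nirenberg, L.} Non-coercive boundary value problems. {\em Comm. Pure Appl. Math. 18} (1965), 443--492.
\bibitem{Ma} {\sc Magnani, V.} Characteristic points, rectifiability and perimeter measure on stratified groups. {\em J. Eur. Math. Soc. 8} (2006), 585--609.
\bibitem{Mo1} {\sc Monti, R.} Lipschitz approximation of $\he$-perimeter minimizing boundaries. {\em Calc. Var. Partial Differential Equations 50} (2014), 171--198.
\bibitem{Mo2} {\sc Monti, R.} Minimal surfaces and harmonic functions in the Heisenberg group. {\em Nonlinear Anal. 126} (2015), 378--393.
\bibitem{MVi} {\sc Monti, R., and Vianello, G.} Plateau's Problem for intrinsic graphs in the Heisenberg Group. arXiv:2507.17714.
\bibitem{MV} {\sc Monti, R., and Vittone, D.} Height estimate and slicing formulas in the Heisenberg group. {\em Anal. PDE 8} (2015), 1421--1454.
\bibitem{NR} {\sc Novack, M., and Resende, R.} Existence of flat blowups at boundary points of anisotropic minimizing hypercurrents. arXiv:2609.18838.
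\bibitem{Pa} {\sc Pauls, S.~D.} Minimal surfaces in the Heisenberg group. {\em Geom. Dedicata 104} (2004), 201--231.
\bibitem{PSTV} {\sc Pinamonti, A., Serra Cassano, F., Treu, G., and Vittone, D.} BV minimizers of the area functional in the Heisenberg group under the bounded slope condition. {\em Ann. Sc. Norm. Super. Pisa Cl. Sci. 14} (2015), 907--935.
\bibitem{PQS} {\sc Pol\'a\v cik, P., Quittner, P., and Souplet, P.} Singularity and decay estimates in superlinear problems via Liouville-type theorems, I. {\em Duke Math. J. 139} (2007), 555--579.
\bibitem{Ru} {\sc Rumin, M.} Formes diff\'erentielles sur les vari\'et\'es de contact. {\em J. Differential Geom. 39} (1994), 281--330.
\bibitem{Sa} {\sc Savin, O.} Small perturbation solutions for elliptic equations. {\em Comm. Partial Differential Equations 32} (2007), 557--578.
\bibitem{Si} {\sc Simon, L.} Schauder estimates by scaling. {\em Calc. Var. Partial Differential Equations 5} (1997), 391--407.
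\bibitem{VP} {\sc Vodop'yanov, S.~K., and Pupyshev, I.~M.} Whitney-type theorems on extension of functions on Carnot groups. {\em Siberian Math. J. 47} (2006), 601--620.
\bibitem{Wh} {\sc White, B.} Regularity of area-minimizing hypersurfaces at boundaries with multiplicity. In {\em Seminar on minimal submanifolds}, Ann. of Math. Stud. 103, Princeton Univ. Press, 1983, pp.~293--301.
\end{thebibliography}
\end{document}
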